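\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\fa}{\mathfrak a}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\sR}{\mathsf R}
\newcommand{\sL}{\mathsf L}
\newcommand{\sP}{\mathsf P}
\newcommand{\w}{\mathsf w}
\newcommand{\sa}{\mathsf a}
\newcommand{\bb}{\mathsf b}
\newcommand{\Lip}{\operatorname{Lip}}

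\begin{document}

\title[Counting with a power saving]{Counting with a power saving for relatively Anosov subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the partial Cartan projections of a Zariski dense relatively $\theta$-Anosov subgroup in arbitrary convex sets, jointly with the two Cartan flags, with a power saving error term. No mixing, Diophantine or cusp hypothesis is needed. We deduce local limit theorems with the optimal rate, complete asymptotic expansions for Euclidean balls and tubes, and local mixing of the Bowen-Margulis-Sullivan measure. The proofs use an exact factorization through a free monoid, which exists in every Zariski dense transverse subgroup.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Edwards, Lee and Oh \cite{ELO} proved local limit theorems and counting asymptotics for the Cartan projections of a transverse subgroup, on the condition that its Bowen-Margulis-Sullivan (BMS) measure is locally mixing. Among relatively Anosov subgroups, this condition was known for Anosov subgroups and for some representations of Fuchsian groups. We prove their conclusions unconditionally for every Zariski dense relatively Anosov subgroup. We also replace their error term, a small negative power of the radius, by a complete asymptotic expansion. The expansion comes from a counting formula with a power saving.

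\medskip
We use the notation of \cite{ELO}. Thus $G=K\exp(\fa^+)K$ is a connected semisimple real algebraic group, $\theta$ is a nonempty set of simple roots, and $\fa_\theta$ is the common kernel of the other simple roots. The space $\fa$ carries a Weyl-invariant inner product, and $\mu_\theta(g)$ is the orthogonal projection to $\fa_\theta$ of the Cartan projection $\mu(g)$. Let $\ii$ be the opposition involution, $w_0$ the longest Weyl element, and $\F_\theta=G/P_\theta$. The Cartan flags of $g=k\exp(\mu(g))l\in K\exp(\fa^+)K$ are
$$x_g=kP_\theta\in\F_\theta,\qquad y_g=l^{-1}w_0P_{\ii\theta}\in\F_{\ii\theta}.$$
Put $q=\dim\fa_\theta$ and $r=(q-1)/2$. In this introduction,
$$\text{$\Ga<G$ is a Zariski dense relatively $\theta$-Anosov subgroup.}$$

Fix a $(\Ga,\theta)$-proper linear form $\psi$ tangent to the growth indicator $\psi_\Ga^\theta$ at a unit vector $u$; see Section \ref{s2}. Set $\delta=\psi(u)$ and $W=\ker\psi$. We write $v=tu+z$ and $\mu_\theta(\ga)=t_\ga u+z_\ga$ with $z,z_\ga\in W$, and normalize $dz$ so that $dv=dt\,dz$ is Euclidean volume. Let $\nu$ and $\nu_\ii$ be the Patterson-Sullivan probability measures for $\psi$ and $\psi\circ\ii$.

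Throughout, $\kappa_1$ and $\kappa_2$ are Lipschitz functions on $\F_\theta$ and $\F_{\ii\theta}$, and
$$\kappa(\ga):=\kappa_1(x_\ga)\kappa_2(y_\ga),\qquad \bar\kappa:=\nu(\kappa_1)\nu_\ii(\kappa_2).$$
The norm of a Lipschitz function is its supremum plus its Lipschitz constant. Every error term below carries a factor $\|\kappa_1\|\|\kappa_2\|$, which we omit.

\subsection*{Counting in convex sets}
The main term is given by a bounded density $\D=\D_{\kappa_1,\kappa_2}$ on $\fa_\theta$, defined in \eqref{dens}.

\begin{theorem}\label{main}
There exist $\eta>0$ and a positive centered Gaussian function $J$ on $W$ with the following properties.
\begin{enumerate}
\item Let $R,T\ge1$. For every convex set $\mathcal K\subset\{v:\psi(v)\le T,\ \|v\|\le RT\}$ and every bounded Lipschitz function $F$ on $\fa_\theta$,
$$\sum_{\mu_\theta(\ga)\in\mathcal K}\kappa(\ga)F(\mu_\theta(\ga))=\int_{\mathcal K}Fe^{\psi}\D\,dv+O_R\bigl(\|F\|e^{(1-\eta)T}\bigr).$$
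\item There are polynomials $P_j$ on $W$, depending bilinearly on $(\kappa_1,\kappa_2)$, with $P_0=\bar\kappa$ and $P_j(-w)=(-1)^jP_j(w)$, such that
$$t^r\D(tu+\sqrt t\,w)=J(w)\sum_{j<n}t^{-j/2}P_j(w)+O_n(t^{-n/2})$$
for every $n$, uniformly in $t\ge1$ and $w\in W$.
\item $\sum_{\psi(\mu_\theta(\ga))\le T}\kappa(\ga)=\delta^{-1}\bar\kappa\,e^T\int_WJ+O(e^{(1-\eta)T})$.
\end{enumerate}
\end{theorem}

\subsection*{Local limit theorems}
\begin{theorem}\label{llt}
Let $F$ be a compactly supported Lipschitz function on $\mathbb R\times W$. Then
\begin{align}
e^{-\delta T}\sum_{\ga\in\Ga}\kappa(\ga)F\Bigl(t_\ga-T,\frac{z_\ga}{\sqrt T}\Bigr)&=\bar\kappa\int e^{\delta s}F(s,w)J(w)\,ds\,dw+O_F(T^{-1/2}),\label{l1}\\
T^re^{-\delta T}\sum_{\ga\in\Ga}\kappa(\ga)F(t_\ga-T,z_\ga)&=\bar\kappa J(0)\int e^{\delta s}F(s,z)\,ds\,dz+O_F(T^{-1}).\label{l2}
\end{align}
For every $\Ga$ and $\psi$ with $q\ge2$, the exponent $1/2$ in \eqref{l1} is optimal.
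\end{theorem}

\subsection*{Counting in balls and tubes}
Let $u$ be the unit vector at which $\psi_\Ga^\theta$ is largest. Then $\psi=\delta\langle u,\cdot\rangle$ is proper and tangent at $u$ \cite[Lemma 5.1]{ELO}.

\begin{theorem}\label{balls}
For this $u$ and any $\e>0$, there are constants $c_j,c_j'$ such that, for every $n$,
\begin{align*}
\sum_{\|\mu_\theta(\ga)\|<T}\kappa(\ga)&=e^{\delta T}\Bigl(\sum_{j<n}c_jT^{-j}+O_n(T^{-n})\Bigr),\\
\sum_{\|\mu_\theta(\ga)\|<T,\ \|z_\ga\|<\e}\kappa(\ga)&=\frac{e^{\delta T}}{T^r}\Bigl(\sum_{j<n}c'_jT^{-j}+O_{n,\e}(T^{-n})\Bigr).
\end{align*}
Here $c_0=\frac{\bar\kappa}\delta\int_WJ(w)e^{-\delta\|w\|^2/2}dw$ and $c_0'=\frac{\bar\kappa}\delta J(0)\operatorname{vol}\{z\in W:\|z\|<\e\}$.
\end{theorem}

\subsection*{Local mixing}
The hypothesis of \cite{ELO} now follows from the counting formula. Let $(\Omega,m)$ be the BMS flow space of $\psi$, recalled in Section \ref{s6}.

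\begin{theorem}\label{mix}
For all $f_1,f_2\in C_c(\Omega)$, the quantity
$$t^r\int_\Omega f_1(x)f_2\bigl(x\exp(tu+\sqrt t\,w)\bigr)\,dm(x)$$
is bounded for $t\ge1$ and $w\in W$. For fixed $w$ it tends to $J(w)m(f_1)m(f_2)$ as $t\to\infty$.
\end{theorem}

\subsection*{Other transverse subgroups}
We prove all four theorems for every Zariski dense $\theta$-transverse subgroup with a \emph{growth gap} at $\psi$ (Definition \ref{gap}). Relative hyperbolicity is used only to verify this condition. The theorems do not extend to all transverse subgroups: for a $\mathbb Z$-cover of a closed hyperbolic surface, the ball count has order $T^{-1/2}e^{\delta T}$ \cite{OP}. For groups without a growth gap we prove only the factorization in Theorem \ref{dec}, and we do not improve \cite{ELO}.

\subsection*{Related work}
Leading asymptotics in balls or tubes were proved for Schottky and Anosov groups in \cite{Q,Sam,ELO1,CO,ELO}. For Anosov groups, Guedes Bonthonneau-Lefeuvre-Weich \cite{GLW} expand correlations under a Diophantine condition, and Chow-Sarkar \cite{CS} prove exponential prime orbit theorems.

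In the presence of cusps, the closest work is that of Kim-Oh-Pan \cite{KOP}. They treat relatively Borel Anosov representations of Fuchsian groups satisfying a root-balance condition. They construct a countable coding from the geometry of the cusps, and obtain local mixing with a complete expansion and the leading term for balls. Canary-Zhang-Zhu-Zimmer \cite{CZZZ} found the leading term in Theorem \ref{main}(3). In rank one, exponential mixing with cusps is due to Li-Pan \cite{LP} and Khalil \cite{Kh}. To our knowledge, the leading terms in Theorems \ref{llt}--\ref{mix} are new for general relatively Anosov groups, and Theorem \ref{main}(1) and the expansions in Theorem \ref{balls} are new for Anosov groups with $q\ge2$.

\subsection*{Proof strategy and organization}
Section \ref{s2} contains the preliminaries. In Section \ref{s3} we factor the elements of $\Ga$ uniquely into irreducible pieces, and show that the pieces grow more slowly than $\Ga$. The construction is a two-sided version of the nice sets of Rivera-Letelier \cite{RL}. Its use is modeled on Lalley's renewal theory \cite{La} and on Ornstein-Zernike theory \cite{CIV}. The growth estimate adapts ideas of Dal'bo-Otal-Peign\'e \cite{DOP} and Yang \cite{Y}.

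Section \ref{s4} bounds the transfer operators at all frequencies by the method of Dolgopyat \cite{Do}, with a norm similar to that of Dyatlov-Jin \cite{DJ}. A Lyapunov weight, as in Harris's ergodic theorem, handles the infinite alphabet. Section \ref{s5} proves Theorems \ref{main}--\ref{balls} by Fourier inversion. Section \ref{s6} proves Theorem \ref{mix} by using the comparison of \cite{ELO} in the opposite direction.

\section{Transverse subgroups and the growth gap}\label{s2}
Let $\Theta=\theta\cup\ii\theta$. From now on $\Ga$ is Zariski dense and \emph{$\theta$-transverse}. This means that $\alpha(\mu(\ga))\to\infty$ as $\ga\to\infty$ for all $\alpha\in\Theta$, and that distinct points of the limit set $\La\subset\F_\Theta$ are in general position. The set $\La$ is $\Ga$-minimal and Zariski dense \cite{Ben}. We call $\Ga$ \emph{relatively $\theta$-Anosov} if, in addition, it is hyperbolic relative to a finite, possibly empty, family of finitely generated subgroups, and $\La$ is equivariantly homeomorphic to the Bowditch boundary.

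Passing to the adjoint group divides our sums by a constant, up to finitely many terms. So we assume in Sections \ref{s2}--\ref{s5} that $G$ has trivial center. Suppose $\ga$ fixes a nonempty open subset of $\La$ pointwise. By minimality this subset is Zariski dense, so $\ga$ acts trivially on $\F_\Theta$. Such elements satisfy $\alpha(\mu(\ga))=0$ for $\alpha\in\Theta$. They therefore form a finite normal subgroup of $\Ga$, which is central and hence trivial. By Baire's theorem, we can fix distinct points $\mathbf e^+,\mathbf e^-\in\La$ such that
\begin{equation}\label{stab}
\operatorname{Stab}_\Ga(\mathbf e^+)=\{e\}.
\end{equation}

\subsection*{Linear estimates}
For $\alpha\in\Theta$, let $(\rho_\alpha,V_\alpha)$ be an irreducible proximal representation whose highest restricted weight $\chi_\alpha$ is a multiple of the fundamental weight of $\alpha$ \cite[Chapter 6]{BQ}. We arrange that $\chi_{\ii\alpha}=\chi_\alpha\circ\ii$. Choose inner products for which $K$ is orthogonal and $\exp\fa$ is symmetric. The two largest singular values of $\rho_\alpha(g)$ are then $e^{\chi_\alpha(\mu(g))}$ and $e^{(\chi_\alpha-\alpha)(\mu(g))}$. The $\chi_\alpha$ with $\alpha\in\theta$ form a basis of $\fa_\theta^*$.

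Let $v_\alpha$ be a unit highest weight vector. For $k\in K$, $x=kP_\theta$ and $y=kw_0P_{\ii\theta}$, we write $x^\alpha$ and $y^\alpha$ for $\pm\rho_\alpha(k)v_\alpha$. Arbitrary flags $x,y$ are in general position exactly when $\langle y^\alpha,x^\alpha\rangle\ne0$ for all $\alpha\in\theta$. The same notation applies to $\Theta$. Put
$$|g|=\sum_{\alpha\in\Theta}\chi_\alpha(\mu(g)),\quad \Delta(g,h)=|g|+|h|-|gh|,\quad \mathsf m(g)=\min_{\alpha\in\theta}\alpha(\mu(g)).$$
The length $|g|$ is symmetric, subadditive, comparable to $\|\mu_\theta(g)\|$, and proper on $\Ga$.

Let $\mathbf X$ be the compact space of tuples $Q=(Q_\alpha)_{\alpha\in\Theta}$ of nonzero positive semidefinite operators on the $V_\alpha$, each taken up to scaling. The group $G$ acts by $Q_\alpha\mapsto\rho_\alpha(g)Q_\alpha\rho_\alpha(g)^*$. Let $o$ be the tuple of identities, and embed $\F_\Theta$ by sending $x$ to the orthogonal projections onto the $x^\alpha$. Then $\La$ is the set of accumulation points of $\Ga o$. Let $d_\alpha(Q,Q')$ be the sine of the Hilbert-Schmidt angle between $Q_\alpha$ and $Q'_\alpha$, and let $d=\max_\alpha d_\alpha$. When measuring distances, we write $g$ for $go$. Using operator norms, define the cocycles
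$$\sigma_\alpha(g,Q)=\tfrac12\log\bigl(\|\rho_\alpha(g)Q_\alpha\rho_\alpha(g)^*\|/\|Q_\alpha\|\bigr)\le\chi_\alpha(\mu(g)).$$
Define $\sigma(g,Q)\in\fa_\theta$ by $\chi_\alpha(\sigma)=\sigma_\alpha$ for $\alpha\in\theta$. On flags this is the partial Iwasawa cocycle, and $\sigma(g,ho)=\mu_\theta(gh)-\mu_\theta(h)$. Call $Q$ \emph{$c$-good for $g$} if $\sum_{\alpha\in\Theta}\sigma_\alpha(g,Q)\ge|g|-c$. Thus $ho$ is $c$-good for $g$ exactly when $\Delta(g,h)\le c$.

\begin{lemma}\label{lin}
The following hold, with constants depending on $c$.
\begin{enumerate}
\item If $Q,Q'$ are $c$-good for $g$, then $\sigma(g,Q)=\mu_\theta(g)+O(1)$,
$$d_\alpha(gQ,gQ')\ll e^{-\alpha(\mu(g))}d_\alpha(Q,Q'),\qquad|\sigma_\alpha(g,Q)-\sigma_\alpha(g,Q')|\ll d_\alpha(Q,Q').$$
\item If $\Delta(g,h)\le c$, then $\alpha(\mu(gh))\ge\alpha(\mu(g))+\alpha(\mu(h))-2c$ for $\alpha\in\Theta$. Moreover $d(x_{gh},x_g)\ll e^{-\mathsf m(g)}$ and $d(y_{gh},y_h)\ll e^{-\mathsf m(h)}$ in Riemannian metrics.
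\item As $g\to\infty$ in $\Ga$, we have $d(gQ,g)\to0$ uniformly over $c$-good $Q$. In particular $d(gh,g)\to0$ uniformly over $h$ with $\Delta(g,h)\le c$, which includes any fixed $h$.
\end{enumerate}
\end{lemma}
\begin{proof}
The linear map $Q_\alpha\mapsto\rho_\alpha(g)Q_\alpha\rho_\alpha(g)^*$ has norm $e^{2\chi_\alpha(\mu(g))}$, which good points attain up to a constant. The ratio of its two largest singular values is $e^{-\alpha(\mu(g))}$. This gives (1), and (3) is the case $Q'=o$. The first claim in (2) follows from submultiplicativity of $\|\wedge^2\rho_\alpha\|$. Next, $x_{gh}^\alpha$ is the image under $\rho_\alpha(g)$ of a vector of norm at most $e^c/\|\rho_\alpha(g)\|$. Its component orthogonal to $x_g^\alpha$ is therefore at most $e^{c-\alpha(\mu(g))}$. Transposing gives the last claim.
\end{proof}

\begin{lemma}\label{trans}
For every $\e>0$ there is $c$ such that $Q\in\Ga o\cup\La$ is $c$-good for $g\in\Ga$ whenever $d(g^{-1},Q)\ge\e$.
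\end{lemma}
\begin{proof}
Otherwise there are counterexamples $(g_n,Q_n)$ with $c=n$, such that $g_n^{-1}\to y\in\La$ and $Q_n\to Q\ne y$. Normalize all operators to norm one. Then $e^{2\sigma_\alpha(g_n,Q_n)-2\chi_\alpha(\mu(g_n))}$ tends to $\langle Q_\alpha y^\alpha,y^\alpha\rangle$. This is positive, because either $Q_\alpha$ is definite or $Q\in\La$ is in general position with $y$. This is a contradiction.
\end{proof}

\subsection*{The growth gap}
The growth indicator is $\psi_\Ga^\theta(v)=\|v\|\inf_{\mathcal C}\tau_{\mathcal C}$. Here $\mathcal C$ runs over open cones containing $v$, and $\tau_{\mathcal C}$ is the abscissa of convergence of $\sum_{\mu_\theta(\ga)\in\mathcal C}e^{-\beta\|\mu_\theta(\ga)\|}$. Directly from this definition,
\begin{equation}\label{dom}
\textstyle\sum_{\ga}e^{-\phi(\mu_\theta(\ga))}<\infty\quad\Longrightarrow\quad\phi\ge\psi_\Ga^\theta\qquad(\phi\in\fa_\theta^*).
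\end{equation}
A form $\psi\ge\psi_\Ga^\theta$ is \emph{tangent} at $u$ if equality holds at $u$. It is \emph{proper} if $\ell(\ga):=\psi(\mu_\theta(\ga))\to+\infty$ as $\ga\to\infty$. A \emph{Patterson-Sullivan measure} for $\phi\in\fa_\theta^*$ is a probability measure $\nu'$ on the limit set in $\F_\theta$ with
\begin{equation}\label{PS}
\nu'(f\circ\ga^{-1})=\nu'\bigl(fe^{-\phi(\sigma(\ga,\cdot))}\bigr)\qquad(\ga\in\Ga,\ f\in C(\F_\theta)).
\end{equation}
The \emph{exponent} of $\mathcal I\subset\Ga$ is the abscissa of convergence of $\sum_{\ga\in\mathcal I}e^{-\beta\ell(\ga)}$. Call a product $h_1\cdots h_n$ \emph{$c$-straight} if $\Delta(h_i\cdots h_j,h_{j+1}\cdots h_k)\le c$ whenever $i\le j<k$.

\begin{Def}\label{gap}
We say that $\Ga$ has a \emph{growth gap} at a tangent form $\psi$ if
\begin{enumerate}
\item $\ell(\ga)\asymp|\ga|$ outside a finite set;
\item there are $c\ge0$ and a set $\mathcal I\subset\Ga$ of exponent less than $1$ such that every element of $\Ga$ is a $c$-straight product of elements of $\mathcal I$.
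\end{enumerate}
\end{Def}
This is a variant of strong positive recurrence \cite{ST,Y,Wen}. By (1) and tangency, $\Ga$ itself has exponent $1$ \cite[Theorem 4.5]{KOW}.

\begin{lemma}
A relatively $\theta$-Anosov subgroup has a growth gap at every proper tangent form.
\end{lemma}
\begin{proof}
Canary-Zhang-Zimmer \cite[Sections 1.2 and 10]{CZZ2} prove that a proper form has finite critical exponent and is positive on the nonzero vectors of the limit cone, which gives (1). They also prove that every peripheral subgroup has strictly smaller exponent than $\Ga$. Let $\mathcal I$ be the union of a finite symmetric generating set and the finitely many peripheral subgroups. It has exponent less than $1$.

Join $e$ to $\ga$ by a geodesic in the Groves-Manning cusp space \cite{GM}. Consecutive vertices of this geodesic that lie in the Cayley graph differ by elements of $\mathcal I$. This writes $\ga$ as a product. Suppose these products are not uniformly straight. Then there are $g_n,h_n$ with $\Delta(g_n,h_n)\to\infty$ and with $e$ on a geodesic from $g_n^{-1}$ to $h_n$. Along a subsequence, $g_n^{-1}$ and $h_n$ converge to distinct points of the Gromov boundary, which is $\La$. They have the same limits in $\mathbf X$: in both compactifications, the limit of a sequence $\ga_n$ is, after passing to a subsequence, the limit of $\ga_nx$ for all but at most one $x\in\La$. This contradicts Lemma \ref{trans}.
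\end{proof}

\section{Factorization through a free monoid}\label{s3}
Put $O^\pm(\vr)=\{\ga\in\Ga:d(\ga,\mathbf e^\pm)<\vr\}$ and $\vr_0=d(\mathbf e^+,\mathbf e^-)/4$. These sets leave every finite subset of $\Ga$ as $\vr\to0$. Let $c_0$ be given by Lemma \ref{trans} with $\e=\vr_0$. Call $g$ \emph{forward} if $g\in O^+(\vr_0)$ and $g^{-1}\in O^-(\vr_0)$. The next theorem does not require a growth gap.

\begin{theorem}\label{dec}
For every sufficiently small $\vr$, there are sets $U^\pm$ with $O^\pm(\vr/2)\subset U^\pm\subset O^\pm(\vr)$ and nonempty sets $\sA,\sS,\sB\subset\Ga$ as follows.
\begin{enumerate}
\item The monoid $\sT=\{g:gU^+\subset U^+,\ g^{-1}U^-\subset U^-\}$ is free on $\sS$, and $(U^-)^{-1}=\sA\sT$ and $U^+=\sT\sB$. The nontrivial elements of $\sT$ are forward, and they leave every finite set as $\vr\to0$.
\item Call $g$ a \emph{cut} of $\ga$ if $g^{-1}\in U^-$ and $g^{-1}\ga\in U^+$. An element with a cut has a unique expression $as_1\cdots s_nb$ with $a\in\sA$, $s_j\in\sS$, $b\in\sB$ and $n\ge0$. Its cuts are exactly the elements $as_1\cdots s_j$, $0\le j\le n$.
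\item There is a finite set $\mathcal E$ such that $\Ga\setminus\mathcal E^{-1}\sT\mathcal E$ is finite. In particular $\sT$ is Zariski dense.
\end{enumerate}
\end{theorem}
\begin{proof}
\emph{Step 1: Returns.} Write $O_j^\pm=O^\pm(j\vr)$ for $j=1,2$. Call $g\ne e$ a \emph{return} if $gO_2^+$ meets $O_2^+$ and $gO_2^-$ meets $O_2^-$. The inverse of a return is a return. By \eqref{stab}, returns leave every finite set as $\vr\to0$.

For small $\vr$ and any return $g$, exactly one of $g,g^{-1}$ is forward. Indeed, $g^{-1}$ is at distance at least $2\vr_0$ from one of $\mathbf e^\pm$. Suppose it is $\mathbf e^+$. By Lemmas \ref{lin}(3) and \ref{trans}, the set $gO_2^+$ is concentrated near $g$, so $g\in O^+(\vr_0)$. Then $g^{-1}O_2^-$ is concentrated near $g^{-1}$, so $g$ is forward. In the other case the same argument shows that $g^{-1}$ is forward. By the same lemmas, for small $\vr$ every forward return satisfies
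\begin{equation}\label{contr}
d(gx,gx')\le d(x,x')/10,\qquad |gx|\ge|x|+1\qquad(x,x'\in O^+(\vr_0)),
\end{equation}
and $g^{-1}$ satisfies the same inequalities on $O^-(\vr_0)$.

\emph{Step 2: The sets $U^\pm$.} Let $\mathcal R$ be the set of forward returns $g$ such that $g^{-1}O_2^-$ meets $O_1^-$. By \eqref{contr}, these satisfy $g^{-1}O_2^-\subset O_2^-$. We claim that
\begin{equation}\label{quot}
g\ne h\in\mathcal R,\quad gO_1^+\cap hO_1^+\ne\emptyset\quad\Longrightarrow\quad g^{-1}h\in\mathcal R\ \text{ or }\ h^{-1}g\in\mathcal R.
\end{equation}
Put $k=g^{-1}h$. Then $k^{-1}O_2^-\supset k^{-1}g^{-1}O_2^-=h^{-1}O_2^-$, which meets $O_1^-$. By symmetry $kO_2^-$ meets $O_1^-$. So $k$ is a return, and whichever of $k,k^{-1}$ is forward lies in $\mathcal R$.

Let $\mathcal B=\{g\in\mathcal R:gO_1^+\not\subset O_1^+\}$. Define $U^+$ by
$$U^+=O_1^+\setminus\bigcup_{g\in\mathcal B}gU^+.$$
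By \eqref{contr}, this is a recursion on length. For $g\in\mathcal B$, the set $gO_1^+$ has diameter at most $\vr/5$ and is not contained in $O_1^+$. Hence $O^+(\vr/2)\subset U^+$. We prove by induction on $|g|$ that
\begin{equation}\label{nice}
g\in\mathcal R,\quad gU^+\cap U^+\ne\emptyset\quad\Longrightarrow\quad gU^+\subset U^+.
\end{equation}
Let $x_0\in U^+$ with $gx_0\in U^+$. Then $g\notin\mathcal B$, so $gO_1^+\subset O_1^+$. Suppose that $x\in U^+$ and $gx\notin U^+$. Then $gx=hx'$ with $h\in\mathcal B$ and $x'\in U^+$, and \eqref{quot} gives two cases.

If $k=g^{-1}h\in\mathcal R$, then $kx'=x\in U^+$, so $k\notin\mathcal B$. Hence $hO_1^+=gkO_1^+\subset O_1^+$, contradicting $h\in\mathcal B$. If $k=h^{-1}g\in\mathcal R$, then $kx=x'\in U^+$, and $|k|\le|hk|-1=|g|-1$. By induction $kx_0\in U^+$. Hence $gx_0\in hU^+$, contradicting $gx_0\in U^+$. This proves \eqref{nice}.

Construct $U^-$ in the same way, exchanging the signs and replacing each return by its inverse. Applying \eqref{nice} and its analogue to whichever of $g,g^{-1}$ is forward gives
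\begin{equation}\label{markov}
gU^+\cap U^+\ne\emptyset,\quad gU^-\cap U^-\ne\emptyset\quad\Longrightarrow\quad g\in\sT\cup\sT^{-1}.
\end{equation}

\emph{Step 3: Cuts.} A nontrivial $g\in\sT$ is a return. It is forward, since otherwise $|g^nx|$ would decrease by at least $1$ at each step for $x\in U^+$. Let $\sS$ be the set of nontrivial elements of $\sT$ that are not products of two nontrivial ones. Put
$$\sB=U^+\setminus\sS U^+,\qquad\sA=(U^-\setminus\sS^{-1}U^-)^{-1}.$$
By \eqref{contr} and induction on length, $\sS$ generates $\sT$, $U^+=\sT\sB$ and $(U^-)^{-1}=\sA\sT$. So every element with a cut has an expression as in (2).

If $g,h$ are cuts of $\ga$, then $g^{-1}h$ satisfies the hypothesis of \eqref{markov}. The cuts are therefore totally ordered by the relation $g^{-1}h\in\sT$. For $\ga=as_1\cdots s_nb$, each $g_j=as_1\cdots s_j$ is a cut. No cut precedes $g_0$, follows $g_n$, or lies strictly between $g_{j-1}$ and $g_j$, by the definitions of $\sA$, $\sB$ and $\sS$ respectively. So $\ga$ determines the sequence $(g_j)$. This proves (2) and the freeness in (1).

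\emph{Step 4: Proof of (3).} By minimality, there is a finite set $\mathcal E$ that moves each point of $\La$ to within $\vr/5$ of $\mathbf e^+$, and also to within $\vr/5$ of $\mathbf e^-$. For large $\ga$ we can thus choose $f,f'\in\mathcal E$ with $f\ga\in O^+(\vr/4)$ and $f'\ga^{-1}\in O^-(\vr/4)$. By Lemma \ref{lin}(3), the element $g=f\ga f'^{-1}$ satisfies $g^{\pm1}\in O^\pm(\vr/3)$ and $g^{\pm1}U^\pm\subset O^\pm(\vr/2)$ once $\ga$ is large. So $g\in\sT$. Finally, finitely many translates of $\sT$ cover $\Ga$, and the Zariski closure of a semigroup is a group. Hence $\sT$ is Zariski dense.
\end{proof}

\subsection*{Growth of the irreducible pieces}
From now on we assume that $\Ga$ has a growth gap at $\psi$. Let $\sR=\Ga\setminus\sA\sT\sB$, and put
$$\N(\e)=\Ga\setminus O^-(\e)^{-1}O^+(\e).$$

\begin{lemma}\label{sum}
For every $\e>0$, we have $\sum_{\ga\in\N(\e)}e^{-\ell(\ga)}<\infty$.
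\end{lemma}
\begin{proof}
Apply Theorem \ref{dec} with $\vr\le\e/2$. We have $\Delta\le c_0$ on $\sT\times\sT$, so $\ell(s_1\cdots s_n)\le\sum_j\ell(s_j)+Cn$. By freeness, for $\beta>1$,
$$\sum_{n\ge0}\Bigl(e^{-\beta C}\sum_{s\in\sS}e^{-\beta\ell(s)}\Bigr)^n\le\sum_{\ga\in\Ga}e^{-\beta\ell(\ga)}<\infty.$$
Letting $\beta\to1$ gives $\sum_{\sS}e^{-\ell}\le e^C$. Therefore $\sum_{\sS^n}e^{-\ell}<\infty$ for each $n$.

Now write a large $\ga\in\N(\e)$ as $f^{-1}s_1\cdots s_nf'$ with $f,f'\in\mathcal E$. Split the word as $gh$, where both factors have at least $\lfloor n/2\rfloor$ letters. Fix $x\in U^+$. For large $n$, both $hf'$ and $hx\in U^+$ are close to $h$, so $hf'\in O^+(\e)$. Likewise $g^{-1}f\in O^-(\e)$. This contradicts $\ga\in\N(\e)$. Hence $n$ is bounded, and the lemma follows.
\end{proof}

\begin{proposition}\label{tail}
The set $\sA\cup\sS\cup\sB\cup\sR$ has exponent less than $1$.
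\end{proposition}
\begin{proof}
We first show that it lies in $\N(\e)$ for small $\e$. Fix $a_0\in\sA$ and $b_0\in\sB$. Suppose $\ga=gh$ with $g^{-1}\in O^-(\e)$ and $h\in O^+(\e)$. For small $\e$ we have $g,h\ne e$, $g^{-1},(a_0g)^{-1}\in U^-$ and $h,hb_0\in U^+$. So $\ga\notin\sR$. If $\ga$ were in $\sA$, $\sS$ or $\sB$, then $\ga b_0$, $a_0\ga b_0$ or $a_0\ga$ would have a cut not listed in Theorem \ref{dec}(2).

It remains to show that $\N(\e)$ has exponent less than $1$. Write $\ga\in\N(\e)$ as a $c$-straight product of elements of $\mathcal I$. We claim that every consecutive subproduct $\ga_2$ lies in $\N(\e')$, where $\e'$ depends only on $\e$ and $c$. Write $\ga=\ga_1\ga_2\ga_3$, and suppose $\ga_2=gh$ with $g^{-1}\in O^-(\e')$ and $h\in O^+(\e')$. Then $\Delta(g,h)\le c_0$, and
$$|\ga_1g|\ge|\ga_1\ga_2|-|h|\ge|\ga_1|+|g|-c-c_0.$$
So $\Delta(\ga_1,g)\le c+c_0$, and likewise $\Delta(h,\ga_3)\le c+c_0$. For small $\e'$, Lemma \ref{lin}(3) gives $(\ga_1g)^{-1}\in O^-(\e)$ and $h\ga_3\in O^+(\e)$, a contradiction.

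Given $L$, divide the product from left to right into minimal blocks of length at least $L$ and a remainder of length less than $L$. Each block lies in
$$\mathcal J=\{g\in\N(\e'):|g|\ge L\}\cap\bigl(\{g:|g|<L\}\cdot\mathcal I\bigr).$$
By straightness there is $C$, independent of $L$, such that for $0<\beta\le1$,
$$\sum_{\N(\e)}e^{-\beta\ell}\ll_L\sum_{k\ge0}\Bigl(e^C\sum_{\mathcal J}e^{-\beta\ell}\Bigr)^k.$$
By Lemma \ref{sum}, we can choose $L$ so that $e^C\sum_{\mathcal J}e^{-\ell}<1$. The set $\mathcal J$ has exponent less than $1$, because $\mathcal I$ does. By dominated convergence, the strict inequality persists for some $\beta<1$.
\end{proof}

By Definition \ref{gap}(1), it follows that $e^{-\phi\circ\mu_\theta}$ is uniformly summable over $\sA\cup\sS\cup\sB\cup\sR$ for $\phi$ in a neighborhood $\mathcal O\subset\fa_\theta^*$ of $\psi$. We shrink $\mathcal O$ when necessary.

\section{Transfer operators}\label{s4}
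Fix $\vr$ so small that $\mathsf m(s)\ge2c_0+\log10$ for all $s\in\sS$. Let $\Sigma_\infty=\sS^{\mathbb N}$, with shift $\vartheta$. Let $\Sigma$ be the union of $\Sigma_\infty$ and the set $\sT\sB=U^+$ of finite words. A finite word $x$ defines the point $xo\in\mathbf X$, and an infinite word defines a point of $\La$ by passing to the limit. These points are $c_0$-good for every element of $\sT\cup\sA\sT$.

Let $x\wedge x'\in\sT$ be the longest common prefix of $x\ne x'$, and let $[\w]=\w\Sigma_\infty$. For $\xi=\sum_{\alpha\in\theta}\xi_\alpha\chi_\alpha\in\fa_\theta^*$, put
$$D_\xi(\w)=\max_{\alpha\in\theta}(1+|\xi_\alpha|)e^{-\alpha(\mu(\w))},\qquad d_\xi(x,x')=D_\xi(x\wedge x').$$
For $s\in\sS$ and $\w,\w'\in\sT$ we have
\begin{equation}\label{D}
D_\xi(s\w),\ D_\xi(\w s)\le D_\xi(\w)/10,\qquad D_\xi(\w\w')\ge e^{-2|\w'|}D_\xi(\w).
\end{equation}
The first bounds follow from Lemma \ref{lin}(2). The last holds because $\rho_\alpha(\w')$ changes each singular value by a factor of at most $e^{|\w'|}$. Lemma \ref{lin}(1) gives, uniformly in $g\in\sT\cup\sA$,
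\begin{equation}\label{sig}
\|\sigma(g,x)-\sigma(g,x')\|\ll d_0(x,x'),\qquad|\xi(\sigma(g,x)-\sigma(g,x'))|\ll d_\xi(x,x').
\end{equation}

Let $\mathcal H$ be the Banach space of Lipschitz functions on $(\Sigma,d_0)$. The operators
$$\sL_\phi f(x)=\sum_{s\in\sS}e^{-\phi(\sigma(s,x))}f(sx)\qquad(\phi\in\mathcal O+i\fa_\theta^*)$$
act on $\mathcal H$ and depend holomorphically on $\phi$. For real $\phi$, the operator $\sL_\phi$ maps the cone $\{f>0:\Lip(\log f)\le M\}$ into the same cone with constant $C+M/10$. Birkhoff's cone contraction argument \cite{Liv} then gives a simple eigenvalue $\lambda(\phi)>0$ and an eigenfunction $h$ with $\log h\in\mathcal H$. The rest of the spectrum lies in a smaller disc. In particular,
$$\textstyle\sum_{\w\in\sS^n}e^{-\phi(\mu_\theta(\w))}\asymp\lambda(\phi)^n.$$
By Theorem \ref{dec} and Proposition \ref{tail}, the series $\sum_\Ga e^{-\phi\circ\mu_\theta}$ converges exactly when $\lambda(\phi)<1$. Since $\Ga$ has exponent $1$, we get $\lambda(\psi)=1$.

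Fix a real $\phi\in\mathcal O$; the constants below are uniform in $\phi$. For $\sa\in\sS^n$ put $p(\sa,x)=\lambda(\phi)^{-n}e^{-\phi(\sigma(\sa,x))}h(\sa x)/h(x)$, so that $\sum_{\sa\in\sS^n}p(\sa,x)=1$. Define
$$\cP_\xi^nf(x)=\sum_{\sa\in\sS^n}p(\sa,x)e^{i\xi(\sigma(\sa,x))}f(\sa x),\qquad\cP=\cP_0.$$
Then $\cP_\xi$ is conjugate to $\lambda(\phi)^{-1}\sL_{\phi-i\xi}$, and $\log p(\sa,\cdot)$ is uniformly Lipschitz. Let $\pi$ be the stationary probability measure on $\Sigma_\infty$. It satisfies
\begin{equation}\label{gibbs}
\pi[\w\w']\asymp\pi[\w]\pi[\w'],\qquad\int(\cP^nf)f'\,d\pi=\int f\cdot(f'\circ\vartheta^n)\,d\pi.
\end{equation}
There is also $\beta>0$ with $\sum_s\pi[s]e^{2\beta|s|}\ll1$. By \eqref{sig} and the spectral gap of $\cP$, for some $c>0$,
\begin{equation}\label{DF}
\begin{aligned}
\Lip(\cP^n_\xi f)&\le C(1+\|\xi\|)\|f\|_\infty+10^{-n}\Lip(f),\\
\|\cP_\xi^nf\|_\infty&\le\|f\|_{L^1(\pi)}+Ce^{-cn}\|f\|.
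\end{aligned}
\end{equation}

\subsection*{Non-integrability}
For $\sa,\sa'\in\sT$ and $x,x'\in\Sigma_\infty$, put
$$\square(\sa,\sa';x,x')=\sigma(\sa,x)-\sigma(\sa,x')-\sigma(\sa',x)+\sigma(\sa',x').$$
A left-infinite word $y=\cdots s_2s_1$ defines the point $\lim(s_n\cdots s_1)^{-1}o\in\La$, and hence a flag in $\F_{\ii\theta}$. Passing to the limit along suffixes extends $\square$ to such words, with
\begin{equation}\label{cr}
\chi_\alpha(\square(y,y';x,x'))=\log\left|\frac{\langle y^\alpha,x^\alpha\rangle\langle y'^\alpha,x'^\alpha\rangle}{\langle y^\alpha,x'^\alpha\rangle\langle y'^\alpha,x^\alpha\rangle}\right|.
\end{equation}

\begin{lemma}\label{uni}
There are $c_1>0$ and finite sets $\mathcal Y,\mathcal X$ of left-infinite and right-infinite words such that, for all $\xi\in\fa_\theta^*$ and all $\w\in\sT$ outside a fixed finite set,
$$\max_{y,y'\in\mathcal Y,\ x,x'\in\mathcal X}|\xi(\square(y,y';\w x,\w x'))|\ge c_1\max_{\alpha\in\theta}|\xi_\alpha|e^{-\alpha(\mu(\w))}.$$
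\end{lemma}
\begin{proof}
Fix infinite words $y_0,x_0$. By Theorem \ref{dec}(3), the countable sets $y_0\sT$ and $\sT x_0$ give Zariski dense sets of flags. Exhaust them by finite sets. If the lemma fails, there are $\w_n\to\infty$ and $\xi_n$ such that the numbers $c_{\alpha,n}=\xi_{n,\alpha}e^{-\alpha(\mu(\w_n))}$ have maximal modulus $1$, and
$$\xi_n(\square(y,y';\w_nx,\w_nx'))\to0\qquad(y,y'\in y_0\sT,\ x,x'\in\sT x_0).$$
Write $\w_n=k_n\exp(\mu(\w_n))l_n$ and
$$\rho_\alpha(\exp\mu(\w_n))=e^{\chi_\alpha(\mu(\w_n))}\bigl(\langle v_\alpha,\cdot\rangle v_\alpha+e^{-\alpha(\mu(\w_n))}B_{\alpha,n}\bigr).$$
The operator $B_{\alpha,n}$ has norm one and is the identity on the weight space of $\chi_\alpha-\alpha$. Pass to a subsequence along which $k_n,l_n,c_{\alpha,n},B_{\alpha,n}$ converge to $k,l,c_\alpha,B_\alpha$. Omitting $\rho_\alpha$ from the notation, define the rational function
$$\Phi(y,x)=\sum_{\alpha\in\theta}c_\alpha\frac{\langle k^{-1}y^\alpha,B_\alpha lx^\alpha\rangle}{\langle k^{-1}y^\alpha,v_\alpha\rangle\langle v_\alpha,lx^\alpha\rangle}.$$
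Since each $\w_n$ is forward, transversality shows that the denominators do not vanish at our words. Expanding the logarithms in \eqref{cr} to first order gives
$$\Phi(y,x)-\Phi(y,x')-\Phi(y',x)+\Phi(y',x')=0$$
at these words. By Zariski density, the identity holds wherever $\Phi$ is defined.

Choose $\alpha_0\in\theta$ with $c_{\alpha_0}\ne0$, and a nonzero $X$ in the root space of $-\alpha_0$. Then $Xv_\alpha=0$ for $\alpha\ne\alpha_0$, and $Xv_{\alpha_0}$ is a nonzero vector of weight $\chi_{\alpha_0}-\alpha_0$. There are curves of flags with $x(t)^\alpha$ proportional to $l^{-1}\exp(tX)v_\alpha$ and $y(t')^\alpha$ proportional to $k\exp(t'X)v_\alpha$, for all $\alpha$. With these representatives the denominators equal $1$, so
$$\partial_t\partial_{t'}\Phi(y(t'),x(t))\big|_{t=t'=0}=c_{\alpha_0}\|Xv_{\alpha_0}\|^2\ne0.$$
This contradicts the identity above.
\end{proof}

\subsection*{High frequencies}
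\begin{proposition}\label{dolg}
There is $c>0$ such that $\|\cP_\xi^n\|\ll\|\xi\|^2e^{-cn}$ for all $n$ and all sufficiently large $\xi$, uniformly in $\phi\in\mathcal O$.
\end{proposition}
\begin{proof}
Write $D=D_\xi$. We work on $\Sigma_\infty$ until the last step, and $o(1)$ refers to $\xi\to\infty$. The words with $D(\w)\le1$ leave every finite set as $\xi\to\infty$. So they satisfy $D_0(\w)=o(1)$ uniformly.

\emph{Step 1: Stopping words.} Let $\w_\tau(x)$ be the shortest prefix of $x$ with $D\le\tau$. There is $C_1$, independent of $\tau$ and $\xi$, such that
\begin{equation}\label{over}
\mathbb E_\pi\bigl[(\tau/D(\w_\tau(x)))^\beta\bigm|x\in[\w]\bigr]\le C_1\qquad\text{whenever }D(\w)>\tau.
\end{equation}
Indeed, by \eqref{D} the integrand is at most $\sum e^{2\beta|s_{j+1}|}(\tau/D(s_1\cdots s_j))^\beta$. This sum is over the prefixes $s_1\cdots s_j$ of $x$ that extend $\w$ and have $D>\tau$. By \eqref{gibbs}, the factor $e^{2\beta|s_{j+1}|}$ has bounded expectation given $s_1,\dots,s_j$. The remaining factors sum to at most $\sum_{k\ge0}10^{-\beta k}$.

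\emph{Step 2: Three scales.} By \eqref{sig}, choose $\tau_1\le1$ so that $|\xi(\square(\sa,\sa';x,x'))|\le1$ whenever $d_\xi(x,x')\le\tau_1$. Put $\tau_2=(2C_1)^{-1/\beta}\tau_1$. Call $\w$ \emph{admissible} if $\tau_2\le D(\w)\le\tau_1$. By \eqref{over}, disjoint admissible cylinders fill at least half the measure of any cylinder with $D>\tau_1$.

Let $\w$ be admissible. For large $\xi$, the right side in Lemma \ref{uni} is at least $c_1D(\w)/2$. Change $y,y'$ outside their last $m$ letters and $x,x'$ outside their first $m$ letters. By the cocycle identity, \eqref{D} and \eqref{sig}, this changes the left side by $O(10^{-m}D(\w))$. So there are a fixed $m$ and a fixed finite set $\mathsf Y\subset\sS^m$ with the following property. For each admissible $\w$, there are $\sa_1,\sa_2,\bb_1,\bb_2\in\mathsf Y$ such that
\begin{equation}\label{robust}
c_1\tau_2/4\le|\xi(\square(\sa\sa_1,\sa\sa_2;x_1,x_2))|\le1\qquad(\sa\in\sT,\ x_j\in[\w\bb_j]).
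\end{equation}
Put $\tau_3=\frac12\tau_2\min_{\bb\in\mathsf Y}e^{-2|\bb|}$. We call the cylinders $[\w_{\tau_3}(x)]$ \emph{atoms}. They partition $\Sigma_\infty$. By \eqref{D}, each $[\w\bb_j]$ above is a union of atoms.

\emph{Step 3: A majorant.} Let $E\ge1$ be a constant. For $f\in\mathcal H$, let $H_f$ be the function whose value on each atom is the larger of $\sup|f|$ and $E^{-1}\Lip_{d_\xi}(f)$, both taken on that atom. For an integer $N\ge m$, put
$$f'=\cP_\xi^Nf,\qquad M=(\cP^N(H_f^2))^{1/2}.$$
Then $|f'|\le M$. If $x,x'$ lie in one atom, so do $\sa x,\sa x'$ for each $\sa\in\sS^N$. Hence $M(x')=(1+o(1))M(x)$, and \eqref{sig} gives
$$|f'(x)-f'(x')|\le(C_2+10^{-N}E)M(x)\,d_\xi(x,x'),$$
with $C_2\ge1$ independent of $N$ and $E$. Take $E=4C_2$, so that the bracket is at most $E/2$. For $0<\eta<1/2$, let $\mathcal G$ be the union of the atoms on which $|f'|^2\le(1-\eta)M^2$ everywhere. We obtain
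\begin{equation}\label{step}
H_{f'}^2\le(1+o(1))(1-\eta\mathbf 1_{\mathcal G})\,\cP^N(H_f^2).
\end{equation}

\emph{Step 4: Cancellation.} We claim that, if $N$ is large and $\eta$ is small in terms of $N$, then for each admissible $\w$ one of $[\w\bb_1],[\w\bb_2]$ lies in $\mathcal G$. Otherwise there are $x_j\in[\w\bb_j]$ with $|f'(x_j)|^2>(1-\eta)M(x_j)^2$ for $j=1,2$. Put $F_\sa(x)=e^{i\xi(\sigma(\sa,x))}f(\sa x)$. We have the identity
$$M^2-|f'|^2=\sum_{\sa\in\sS^N}p(\sa,\cdot)\Bigl(\bigl(H_f(\sa\,\cdot)^2-|F_\sa|^2\bigr)+|F_\sa-f'|^2\Bigr),$$
in which all terms are nonnegative. Fix $s_0\in\sS$ and let $\sa_k'=s_0^{N-m}\sa_k$ for $k=1,2$. Then $p(\sa'_k,\cdot)\ge p_N$ for some $p_N>0$ independent of $\w$ and $\xi$. Suppose $\eta':=(\eta/p_N)^{1/2}\le1/10$. The identity at $x_j$ gives
$$F_{\sa'_k}(x_j)=(1+O(\eta'))f'(x_j),\qquad H_f(\sa'_kx_j)\le2|f(\sa_k'x_j)|.$$
Once $10^{-N}\le\tau_3$, the cylinder $[\sa'_k\w]$ lies in a single atom. Therefore $f(\sa_k'x_2)=(1+O(10^{-N}))f(\sa'_kx_1)$. Combining these relations gives
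$$e^{i\xi(\square(\sa_1',\sa_2';x_1,x_2))}=1+O(\eta'+10^{-N}).$$
This contradicts \eqref{robust} for large $N$ and small $\eta$, and proves the claim. By Step 2 and \eqref{gibbs}, there is thus $c_2>0$ such that
\begin{equation}\label{dense}
\pi(\mathcal G\mid[\w])\ge c_2\qquad\text{whenever }D(\w)>\tau_1.
\end{equation}

\emph{Step 5: A weight.} The function $V(x)=(\tau_3/D(\w_{\tau_3}(x)))^\beta\ge1$ is constant on atoms, and $\pi(V)\le C_1$. Let $[\w]$ be an atom. Let $\w'$ be $\w$ with its first $N$ letters deleted, or $e$ if $\w$ is shorter. Then $D(\w')\ge10^ND(\w)$ for large $\xi$. By \eqref{gibbs}, the law of $\vartheta^Nx$ given $x\in[\w]$ is comparable to $\pi(\cdot\mid[\w'])$, with constants independent of $N$.

If $D(\w')\le\tau_3$, then $V\circ\vartheta^N\le10^{-\beta N}V$ on $[\w]$. Otherwise \eqref{over} applies to $\w'$. So there is $C_3$, independent of $N$, such that for large $N$,
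$$\mathbb E_\pi[V\circ\vartheta^N\mid[\w]]\le\max\{V/2,C_3\}\quad\text{on }[\w].$$
If $V\le2C_3$ on $[\w]$, then $D(\w')\ge10^N\tau_3(2C_3)^{-1/\beta}>\tau_1$ for large $N$. In that case \eqref{dense} gives $\pi(\vartheta^{-N}\mathcal G\mid[\w])\ge c_3>0$.

Now fix $N$ and then $\eta$. Put $\e=\eta c_3/(2C_3)$ and $\widetilde V=1+\e V$. The conditional expectation of $((1-\eta\mathbf 1_{\mathcal G})\widetilde V)\circ\vartheta^N$ on an atom is at most $1-\eta c_3/2$ if $V\le2C_3$. Otherwise it is at most $1+\e V/2$. In both cases it is at most $(1-c_4)\widetilde V$ for a fixed $c_4>0$. Since $H_f$ is constant on atoms, \eqref{step} and \eqref{gibbs} give
$$\int H_{f'}^2\widetilde V\,d\pi\le(1+o(1))(1-c_4)\int H_f^2\widetilde V\,d\pi.$$

\emph{Step 6: Conclusion.} We have $H_f\le\|f\|$, because $d_\xi\ge d_0$. Iterating the last inequality gives $\|\cP_\xi^nf\|_{L^2(\pi)}\ll e^{-cn}\|f\|$ for large $\xi$. By \eqref{DF} we get, on all of $\Sigma$, first $\|\cP_\xi^{2n}f\|_\infty\ll\|\xi\|e^{-cn}\|f\|$ and then $\|\cP_\xi^{3n}f\|\ll\|\xi\|^2e^{-cn}\|f\|$, after decreasing $c$.
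\end{proof}

\begin{proposition}\label{res}
\begin{enumerate}
\item For each $\e>0$, we have $\|(1-\sL_{\phi+i\xi})^{-1}\|\ll_\e(1+\|\xi\|)^2$ when $\|\xi\|\ge\e$ and $\phi$ lies in a neighborhood of $\psi$ depending on $\e$.
\item The Hessian of $\log\lambda$ at $\psi$ is positive definite.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) For large $\xi$, use Proposition \ref{dolg} and $\lambda(\psi)=1$. By compactness it remains to show that $\cP_\xi$ has spectral radius less than $1$ when $\phi=\psi$ and $\xi\ne0$. The unit ball of $\mathcal H$ is precompact in $L^1(\pi)$. So \eqref{DF} and Hennion's theorem \cite{HH} show that $\cP_\xi$ has spectral radius at most $1$ and essential spectral radius less than $1$.

Suppose $f\ne0$ is an eigenfunction with eigenvalue of modulus one. Then $|f|\le\cP^n|f|\to\pi(|f|)$, so $|f|$ is a nonzero constant on $\Sigma_\infty$. Hence $e^{i\xi(\sigma(\sa,x))}f(\sa x)$ is independent of $\sa\in\sS^n$ for $x\in\Sigma_\infty$. It follows that $\xi(\square)\in2\pi\mathbb Z$ on infinite words. But for long $\w$, Lemma \ref{uni} and \eqref{sig} give a value with $0<|\xi(\square)|<2\pi$.

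(2) Let $\xi\ne0$. By the spectral gap, there are a constant $c$ and $f\in\mathcal H$ such that $Y(s,x)=\xi(\sigma(s,x))-c+f(sx)-f(x)$ satisfies $\sum_sp(s,x)Y(s,x)=0$. The operator with weights $pe^{-tY}$ is conjugate to $e^{tc}\sL_{\psi+t\xi}$. Applying it to the constant function shows that the second derivative of $\log\lambda(\psi+t\xi)$ at $0$ is $\int\sum_spY^2\,d\pi$. If this vanished, then $Y=0$ on $\Sigma_\infty$, and so $\xi(\square)=0$ on infinite words. This contradicts Lemma \ref{uni}.
\end{proof}

\section{Local limit theorems and counting}\label{s5}
\subsection*{The Poincar\'e series}
Put $Z(\phi)=\sum_{\ga\in\Ga}\kappa(\ga)e^{-\phi(\mu_\theta(\ga))}$.

\begin{lemma}\label{series}
On $\mathcal O+i\fa_\theta^*$ there are holomorphic families $\mathsf f_\phi\in\mathcal H$, $\Upsilon_\phi\in\mathcal H^*$ and $Z_0(\phi)\in\mathbb C$ such that, when $\lambda(\operatorname{Re}\phi)<1$,
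$$Z(\phi)=\Upsilon_\phi\bigl((1-\sL_\phi)^{-1}\mathsf f_\phi\bigr)+Z_0(\phi).$$
Here $\mathsf f_\phi$ is linear in $\kappa_1$ and has norm $O(1+\|\operatorname{Im}\phi\|)$, $\Upsilon_\phi$ is linear in $\kappa_2$, and both $\Upsilon_\phi$ and $Z_0$ are bounded.
\end{lemma}
\begin{proof}
For $\omega\in\Sigma$, put
$$\mathsf f_\phi(\omega)=\sum_{a\in\sA}e^{-\phi(\sigma(a,\omega))}\kappa_1(x_{a\omega}),$$
where $x_{a\omega}$ is the flag of $a\omega$ if $\omega$ is infinite. By Lemma \ref{lin}(2), the functions $\omega\mapsto\kappa_1(x_{a\omega})$ are uniformly Lipschitz. So \eqref{sig} and Proposition \ref{tail} give the claims on $\mathsf f_\phi$.

Let $\omega=s_1\cdots s_nb$. Put $\partial(\omega)=\kappa_2(y_\omega)-\kappa_2(y_{s_1^{-1}\omega})$ if $n\ge1$, and $\partial(b)=\kappa_2(y_b)$. By Lemma \ref{lin}(2), both $\partial(\omega)$ and $\kappa_2(y_{a\omega})-\kappa_2(y_\omega)$ are $O(10^{-n})$. We may assume $\lambda<2$ on $\mathcal O$. Then
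$$\Upsilon_\phi(f)=\sum_{\omega\in\sT\sB}\partial(\omega)e^{-\phi(\mu_\theta(\omega))}f(\omega)$$
is bounded and holomorphic. Now $\kappa_2(y_\omega)$ is the sum of $\partial$ over the suffixes of $\omega$. The cocycle identity therefore gives
$$\sum_{a\in\sA,\ \omega\in\sT\sB}\kappa_1(x_{a\omega})\kappa_2(y_\omega)e^{-\phi(\mu_\theta(a\omega))}=\sum_{n\ge0}\Upsilon_\phi(\sL_\phi^n\mathsf f_\phi).$$
By Theorem \ref{dec}(2), the left side differs from $Z(\phi)$ by the sum over $\sR$ and by the replacement of $y_{a\omega}$ with $y_\omega$. Both differences converge uniformly on $\mathcal O+i\fa_\theta^*$.
\end{proof}

For $s\in\mathbb C$ and $\zeta\in W^*_{\mathbb C}$, let $\phi_{s,\zeta}(tu+z)=(\delta+s)t+\zeta(z)$. Near $\psi$, the eigenvalue $\lambda$ and its rank-one projection extend holomorphically. We have $\ell(\w)\gg n$ for $\w\in\sS^n$ and large $n$, so $\partial_s\lambda<0$ at the origin. Hence $\{\lambda=1\}$ is locally the graph $s=\sP(\zeta)$ of a holomorphic function, which is real for real $\zeta$ and has $\sP(0)=0$.

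For real $\zeta$ and $s>\sP(\zeta)$, the series converges at $\phi_{s,\zeta}$. Evaluating \eqref{dom} at $u$ gives $s\ge0$. So $\sP\ge0$ for real $\zeta$, and $d\sP(0)=0$. By Proposition \ref{res}(2),
$$\sP(\zeta)=\tfrac12\mathcal Q(\zeta)+O(\|\zeta\|^3),\qquad\mathcal Q\text{ positive definite}.$$
In particular, the Manhattan hypersurface, which consists of the forms of critical exponent one, is real analytic near $\psi$ with definite second fundamental form. For its $C^1$ regularity, see \cite{KOZ,RW}.

By Lemma \ref{series}, near the origin we have
\begin{equation}\label{pole}
Z(\phi_{s,\zeta})=\frac{\Xi(\zeta;\kappa_1,\kappa_2)}{s-\sP(\zeta)}+\text{a holomorphic function}.
\end{equation}
The holomorphic function $\Xi$ is the product of a bounded linear functional of $\kappa_1$ and one of $\kappa_2$. For $\kappa_1=\kappa_2=1$ and real $\phi$, we have $\mathsf f_\phi>0$ and $\Upsilon_\phi(h)>0$. So $\Xi(\zeta;1,1)>0$ for real $\zeta$. For such $\zeta$,
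$$\nu_\zeta(\kappa_1):=\Xi(\zeta;\kappa_1,1)/\Xi(\zeta;1,1)$$
is the limit of the normalized Poincar\'e series as $s\downarrow\sP(\zeta)$. The series diverges at this limit. By Patterson's construction, $\nu_\zeta$ thus satisfies \eqref{PS} for $\phi_{\sP(\zeta),\zeta}$. In the divergent case the Patterson-Sullivan measure is unique \cite[Theorem 1.4]{CZZ1}, so $\nu_0=\nu$. The same argument applies to $\kappa_2$. Hence $\Xi(0;\kappa_1,\kappa_2)=\Xi(0;1,1)\bar\kappa$.

\subsection*{Fourier inversion}
Choose $\e_0>0$ so that \eqref{pole} holds for $|s|,\|\zeta\|\le3\e_0$. Require also that $\operatorname{Re}\sP(i\xi)\le-\mathcal Q(\xi)/4$ and $|\sP(i\xi)|\le\e_0$ on $\mathcal U=\{\xi\in W^*:\|\xi\|\le\e_0\}$. Write $\Xi(\zeta)=\Xi(\zeta;\kappa_1,\kappa_2)$, and define
\begin{equation}\label{dens}
\D(tu+z)=\frac{\mathbf 1_{t>0}}{(2\pi)^{q-1}}\int_{\mathcal U}\Xi(i\xi)\,e^{t\sP(i\xi)+i\xi(z)}\,d\xi.
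\end{equation}
When $q=1$, the space $W^*$ is a point of mass one.

\begin{proposition}\label{smooth}
There is $\eta_0\in(0,\delta)$ such that, for all $F\in C_c^\infty(\fa_\theta)$,
$$\Bigl|\sum_{\ga\in\Ga}\kappa(\ga)e^{-\ell(\ga)}F(\mu_\theta(\ga))-\int F\D\,dv\Bigr|\ll\sum_{|j|\le q+4}\int e^{-\eta_0t}|\partial^jF|\,dv.$$
\end{proposition}
\begin{proof}
Put $\widehat F(s,\xi)=\int F(tu+z)e^{st+i\xi(z)}\,dt\,dz$ and
$$\widetilde Z(s,\xi)=Z(\phi_{s,i\xi})-\mathbf 1_{\mathcal U}(\xi)\frac{\Xi(i\xi)}{s-\sP(i\xi)}.$$
For $\operatorname{Re}s>0$, the second term is the Fourier-Laplace transform of $\D$. By Fourier inversion, the difference to be estimated equals
$$(2\pi)^{-q}\int_{W^*}\int_{\mathbb R}\widehat F(\eta_0+i\tau,\xi)\,\widetilde Z(\eta_0+i\tau,\xi)\,d\tau\,d\xi.$$
If $\eta_0$ is small, then $\widetilde Z$ is holomorphic in $s$ and $O((1+|s|+\|\xi\|)^3)$ on the strip $|\operatorname{Re}s|\le\eta_0$. For $\xi\in\mathcal U$ and $|\operatorname{Im}s|\le2\e_0$, this follows from \eqref{pole}. Elsewhere it follows from Lemma \ref{series} and Proposition \ref{res}(1). Move the line of integration to $\operatorname{Re}s=-\eta_0$, and integrate by parts $q+4$ times in $\widehat F$.
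\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) Let $\varphi_\e$ be a smooth approximate identity supported in the ball of radius $\e$, and put $F_\e=(F\mathbf 1_{\mathcal K})*\varphi_\e$. By convexity, the $3\e$-neighborhood of $\partial\mathcal K$ has volume $O_R(\e T^{q-1})$. So $|F\mathbf 1_{\mathcal K}-F_\e|\ll\|F\|G_\e$, where $G_\e$ is smooth, is supported within $3\e$ of $\mathcal K$, and satisfies $\int G_\e\ll\e T^q$ and $|\partial^jG_\e|\ll\e^{-|j|}$. Apply Proposition \ref{smooth} to $e^\psi F_\e$, and also to $e^\psi G_\e$ with $\kappa_1=\kappa_2=1$. Since $\D$ is bounded, the total error is
$$\ll_R\|F\|\,T^q\bigl(\e e^T+\e^{-q-4}e^{(1-\eta_0/\delta)T}\bigr).$$
Taking $\e=e^{-\eta_0T/((q+5)\delta)}$ proves (1).

(2) Replace $\xi$ by $\xi/\sqrt t$ in \eqref{dens}. For $\|\xi\|\le t^{1/10}$, Taylor's formula gives
$$\Xi(i\xi/\sqrt t)e^{t\sP(i\xi/\sqrt t)}=e^{-\mathcal Q(\xi)/2}\sum_{j<n}t^{-j/2}\widetilde P_j(i\xi)+O(t^{-n/2}e^{-\mathcal Q(\xi)/4}).$$
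Here $\widetilde P_j$ is a polynomial with the parity of $j$, and $\widetilde P_0=\Xi(0)$. The range $\|\xi\|>t^{1/10}$ contributes $O(e^{-ct^{1/5}})$. Taking Fourier transforms proves (2), with
$$J(w)=(2\pi)^{1-q}\,\Xi(0;1,1)\int_{W^*}e^{-\mathcal Q(\xi)/2+i\xi(w)}\,d\xi.$$

(3) Repeat the proofs of Proposition \ref{smooth} and of (1) for functions of $t$ alone, with $\xi=0$ fixed. The density is then $\Xi(0)\mathbf 1_{t>0}$, and $\Xi(0)=\bar\kappa\int_WJ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{llt}]
By Theorem \ref{main}(1), we may replace the sums by integrals against $e^\psi\D$, with an exponentially small error. By Theorem \ref{main}(2), uniformly for bounded $s,w,z$,
\begin{align*}
T^r\D((T+s)u+\sqrt T\,w)&=J(w)\bigl(\bar\kappa+T^{-1/2}P_1(w)\bigr)+O(T^{-1}),\\
T^r\D((T+s)u+z)&=J(0)\bar\kappa+O(T^{-1}).
\end{align*}
The second line uses that $J$ is even and $P_1$ is odd. This proves \eqref{l1} and \eqref{l2}.

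For optimality, it suffices to find $\kappa_1$ with $P_1\ne0$ when $\kappa_2=1$. If $\nu(\kappa_1)=0$, then $\widetilde P_1$ is $\Xi(0;1,1)$ times the derivative of $\nu_\zeta(\kappa_1)$ at $\zeta=0$. Suppose that this always vanishes. Since $\nu_\zeta(1)=1$, the derivative of $\nu_\zeta$ then vanishes on all Lipschitz functions. Differentiate \eqref{PS} in a direction $\zeta\ne0$, extended to $\fa_\theta$ by $\zeta(u)=0$. We obtain $\zeta(\sigma(\ga,x))=0$ for all $\ga\in\Ga$ and all $x$ in the support of $\nu$, which is the limit set. This contradicts Lemma \ref{uni}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{balls}]
Balls and truncated tubes are convex, and $\psi\le\delta T$ on them. So it suffices to expand the integral of $e^{\delta t}\D$ over these sets.

For the ball, write $v=tu+\sqrt t\,w$, so that $dv=t^r\,dt\,dw$. The condition $\|v\|<T$ becomes $\|w\|^2<\varsigma$, where
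$$\varsigma=(T^2-t^2)/t,\qquad t=\sqrt{T^2+\varsigma^2/4}-\varsigma/2.$$
The region $\varsigma>T^{1/4}$ contributes $O(T^qe^{\delta T-\delta T^{1/4}/3})$. On the rest, apply Theorem \ref{main}(2) with $2n$ terms. The remainder contributes $O(T^{-n}e^{\delta T})$, since the slices have volume $O(\varsigma^r)$. The odd terms integrate to zero. The term of index $2j$ gives
$$\int_0^{T^{1/4}}t^{-j}e^{\delta t}\Bigl|\frac{dt}{d\varsigma}\Bigr|\Bigl(\int_{\|w\|^2<\varsigma}JP_{2j}\,dw\Bigr)d\varsigma.$$
The inner integral is bounded. The factor before it equals $\frac12T^{-j}e^{\delta T}e^{-\delta\varsigma/2}$ times a function with a Taylor expansion in $T^{-1}$. That expansion has constant term $1$, and its coefficients and remainders are polynomially bounded in $\varsigma$. Integrating term by term gives the expansion and the value of $c_0$.

For the tube, each $JP_j$ has the parity of $j$. So $t^r\D(tu+z)$ has an expansion in integer powers of $t^{-1}$ with leading term $J(0)\bar\kappa$, uniformly for $\|z\|<\e$. Integrate over $T/2<t<\sqrt{T^2-\|z\|^2}$, and then over $z$. The range $t\le T/2$ is negligible.
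\end{proof}

\section{Local mixing}\label{s6}
Define $\mathsf G(x,y)\in\fa_\theta$ by $\chi_\alpha(\mathsf G(x,y))=-\log|\langle y^\alpha,x^\alpha\rangle|$. This is $2\mathcal G$ in the notation of \cite{ELO}. Let $\widetilde\Omega$ be the set of triples $(x,y,b)$, where $x\in\F_\theta$ and $y\in\F_{\ii\theta}$ are limit flags in general position and $b\in\fa_\theta$. The action $\ga(x,y,b)=(\ga x,\ga y,b+\sigma(\ga,x))$ is proper \cite[Theorem 9.1]{KOW}, and $\exp\fa_\theta$ acts by translating $b$. The measure $e^{\psi(\mathsf G(x,y))}d\nu(x)\,d\nu_\ii(y)\,db$ induces $m$ on $\Omega=\Ga\backslash\widetilde\Omega$.

Put $\mathsf v_\ga(x,y)=\sigma(\ga,x)+\mathsf G(x,\ga^{-1}y)$. We use the following comparison from \cite[Lemmas 3.4 and 3.5]{ELO}, whose proofs do not involve mixing. Let $\mathcal C$ be a compact set of pairs in general position, and let $x,y$ be limit flags. Suppose that either
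\begin{itemize}
\item $(x,y_\ga),(x_\ga,y)\in\mathcal C$ and $\ga$ is large, or
\item $(x,\ga^{-1}y),(\ga x,y)\in\mathcal C$ and $\psi(\mathsf v_\ga(x,y))$ is large.
\end{itemize}
Then $(\ga x,\ga^{-1}y,\mathsf v_\ga(x,y))$ is within $O_{\mathcal C}(e^{-\mathsf m(\ga)})$ of $(x_\ga,y_\ga,\mu_\theta(\ga))$.

\begin{proof}[Proof of Theorem \ref{mix}]
Write $f_j$ as the sum of the $\Ga$-translates of $e^{-\psi\circ\mathsf G}\hat f_j$ on $\widetilde\Omega$. Here $\hat f_j$ is continuous and compactly supported on the space of all triples with flags in general position. Then $m(f_j)=\int\hat f_j\,d\nu\,d\nu_\ii\,db$. Unfolding and using \eqref{PS} for $\nu_\ii$, as in \cite[Section 4]{ELO}, shows that the correlation at $v=tu+z$ equals
$$\sum_{\ga\in\Ga}\int e^{-\psi(\mathsf v_\ga)}\hat f_1(\ga x,y,b+\mathsf v_\ga-v)\,\hat f_2\bigl(x,\ga^{-1}y,b+\mathsf G(x,\ga^{-1}y)\bigr)\,db\,d\nu(x)\,d\nu_\ii(y).$$
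Replacing $(\ga x,\ga^{-1}y,\mathsf v_\ga)$ by $(x_\ga,y_\ga,\mu_\theta(\ga))$ turns this into
\begin{equation}\label{model}
\sum_{\ga\in\Ga}e^{-\ell(\ga)}\mathsf K(x_\ga,y_\ga,\mu_\theta(\ga)-v),
\end{equation}
where
$$\mathsf K(x',y',b')=\int\hat f_1(x',y,b+b')\,\hat f_2(x,y',b+\mathsf G(x,y'))\,db\,d\nu(x)\,d\nu_\ii(y).$$
The function $\mathsf K$ is continuous and compactly supported. Its integral against $d\nu\,d\nu_\ii\,db'$ is $m(f_1)m(f_2)$.

For large $t$, the comparison applies wherever either integrand is nonzero. So only elements with $\|\mu_\theta(\ga)-v\|\le C$ contribute, and they tend to infinity with $t$. Proposition \ref{smooth} and Theorem \ref{main}(2) give
\begin{equation}\label{loc}
\sum_{\|\mu_\theta(\ga)-v\|\le C}e^{-\ell(\ga)}\ll t^{-r},
\end{equation}
uniformly in $z$. By uniform continuity, the correlation therefore differs from \eqref{model} by $o(t^{-r})$, uniformly in $z$. This proves the uniform bound for large $t$. For bounded $t$ it follows from the Cauchy-Schwarz inequality.

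Now take $z=\sqrt t\,w$. Suppose first that $\mathsf K=\kappa_1\otimes\kappa_2\otimes F$ with smooth factors. By Proposition \ref{smooth} and Theorem \ref{main}(2), the product of $t^r$ and \eqref{model} tends to $J(w)\bar\kappa\int F$. A general $\mathsf K$ is a uniform limit of finite sums of such products, supported in a fixed compact set. The bound \eqref{loc} controls the approximation error, and the theorem follows.
\end{proof}

\end{document}
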